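\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Assumption}{Assumption}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Fc{\mathcal F}
\def\Gc{\mathcal G}
\def\Ac{\mathcal A}
\def\Bc{\mathcal B}
\def\Ec{\mathcal E}
\def\Rc{\mathcal R}
\def\Tr{{\rm Tr}}
\def\eps{\varepsilon}
\def\sz{{\sf z}}

\title{The Rate of Weak Approximation of Second Order Backward Stochastic Differential Equations under Monotonicity Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Second order backward stochastic differential equations (2BSDEs) can be approximated by replacing the driving martingale with a controlled random walk. We determine the exponent of the rate of this approximation. If the steps of the walk have moments of order $p\in(2,6]$, then the error after $n$ steps is at most $n^{1/p-1/2}$, up to an arbitrarily small loss in the exponent, and this is optimal. The data are Lipschitz functions of the path, the dimension is arbitrary, the volatility may degenerate, and the generator is Lipschitz in $z$ and only continuous and monotone in $y$. We also obtain the exponent $1/3$ in Peng's central limit theorem, and for the Euler and piecewise constant approximations of controlled diffusions. The proofs rest on a new strong invariance principle. A martingale in $\R^D$ with bounded conditional sixth moments can be followed, causally and within distance $n^{1/6+o(1)}$, by a martingale whose increments have any prescribed conditional laws with the same covariances and the same moment bound. The exponent $1/6$ is optimal, and lies below the exponent $1/4$ given by Skorokhod's embedding.
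\end{abstract}

\section{Introduction}

Since the work of Pardoux and Peng \cite{pp}, backward stochastic differential equations (BSDEs) have been the standard probabilistic description of semilinear parabolic PDEs and of their path-dependent versions. They can be computed by replacing the Brownian motion with a random walk \cite{bdm}, and in the Markovian case the error of this procedure is well understood \cite{bggl}.

Second order BSDEs (2BSDEs) were introduced by Cheridito, Soner, Touzi and Victoir \cite{cstv} to bring fully non-linear PDEs within the reach of such methods. Soner, Touzi and Zhang \cite{stz} proved that they are well posed for Lipschitz generators. Possama\"i \cite{pos} replaced the Lipschitz condition in $y$ by a monotonicity condition, and Popier and Zhou \cite{pz} then removed his assumption of linear growth. In all these works, the solution is the supremum of a family of BSDEs indexed by the volatility of the canonical process. The natural scheme is therefore a backward induction along a random walk whose covariance is chosen at each step. Its convergence was proved by Dolinsky, Nutz and Soner \cite{dns} for Peng's $G$-expectation, and by Possama\"i and Tan \cite{pt} for 2BSDEs.

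Much less is known about the rate. For Lipschitz data and $n$ time steps, the available bounds are the following.
\begin{itemize}
\item For path-dependent control problems, Dolinsky \cite{dol} and Tan \cite{tan} obtained the exponent $1/8$. For path-dependent 2BSDEs with a general non-linearity in $(y,z)$, we know of no rate.
\item In the Markovian case, the scheme of Fahim, Touzi and Warin \cite{ftw} has the exponent $1/4$ on one side and $1/10$ on the other. For piecewise constant controls, the exponent $1/6$ of Krylov \cite{k99} was raised to $1/4$ by Jakobsen, Picarelli and Reisinger \cite{jpr}.
\item When the generator vanishes and the payoff depends on the terminal position only, the convergence is Peng's central limit theorem \cite{peng}. Krylov \cite{k20} proved the exponent $1/6$, and $1/4$ when the fourth moments are bounded and the third moments vanish. In the non-degenerate case, Song \cite{song} obtained an exponent which depends on the ellipticity.
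\end{itemize}

Our aim is to prove the exponent $1/2-1/p$ for steps with moments of order $p\le 6$, and hence the exponent $1/3$ for the usual schemes. Let us describe the idea. The Markovian estimates above rely on smoothing the value function, which calls for convexity in $(y,z)$. We read the 2BSDE forward instead. Once the volatility and $Z$ are chosen, the pair formed by the canonical process and $Y$ is, up to a drift, a martingale in $\R^{d+1}$. It is enough to follow this martingale with one built from the other kind of noise. The coupling has to be \emph{causal}, so that the controls of the first model remain admissible in the second. It also has to allow degenerate covariances, even if the original problem is uniformly elliptic.

The classical couplings do not meet these needs. The theorem of Koml\'os, Major and Tusn\'ady \cite{kmt} concerns independent steps and looks into the future. For real martingales, Skorokhod's embedding gives an error of order $n^{1/4}$ \cite{str}, and the results we know in higher dimension, such as \cite{mp,cmu}, do not go below this order. We reach the order $n^{1/6}$ by prescribing the conditional law of the gap between the two martingales, given the past of the first one. A mismatch of third moments can be absorbed by letting the variance of this law fluctuate. Left alone, the variance performs a random walk of size $n^{1/2}$, which gives back a gap of order $n^{1/4}$. We confine it to size $\delta^2$ by a small martingale transform, which costs $n^{1/2}/\delta^2$, and the two errors balance at $\delta=n^{1/6}$.

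Realizing a prescribed conditional law by a change of measure is an idea from filtering, close to the intertwining of Rogers and Pitman \cite{rp}. We control the variance through the Golden--Thompson inequality, as in Ahlswede and Winter \cite{aw}. The exponent $1/3$ also appears in \cite{bbpsz}, for i.i.d.\ steps and a distance which penalizes time delays.

The results are stated in Section \ref{s.prel}. The rates are deduced from the coupling theorem in Section \ref{s.rate}, and this theorem is proved in Section \ref{s.coup}. The Appendix contains an algebraic lemma and the lower bound for causal couplings.

\section{Preliminaries}\label{s.prel}

Let $\Omega:=\{\omega\in C([0,T],\R^d):\omega_0=0\}$, with the uniform norm $\|\cdot\|$. We write $|\cdot|$ for the Euclidean and operator norms, and $\|\cdot\|_r$ for the $L^r$ norm of a random variable. Negative powers of a non-negative matrix are understood as pseudo-inverses.

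\subsection{The measures}

We fix $p\in(2,6]$, $L>0$, and a non-empty set $\Theta$ of probability measures on $\R^d$ such that
$$\int x\,\mu(dx)=0\quad\text{and}\quad\int|x|^p\mu(dx)\le L,\quad\text{for all }\mu\in\Theta.$$
These are the possible laws of a step of the walk. Let $a_\mu$ be the covariance matrix of $\mu$, and let $\Ac:=\{a_\mu:\mu\in\Theta\}$. The matrices of $\Ac$ may be singular.

Let $W$ be a $d$-dimensional Brownian motion. A \emph{control} is a process $\alpha$ with values in $\Ac$, progressively measurable for the filtration of $W$, and we set $X^\alpha_t:=\int_0^t\alpha_r^{1/2}dW_r$. When $\Ac$ is an interval of positive definite matrices, the laws of the processes $X^\alpha$ are the martingale measures used in \cite{pos}.

\subsection{The non-linear generator}

We consider a terminal condition $\xi:\Omega\to\R$ and a generator of the form
$$F_t(\omega,y,z,a)=f_t(\omega,y,a^{1/2}z,a),\qquad (t,\omega,y,z,a)\in[0,T]\times\Omega\times\R\times\R^d\times\Ac.$$

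\begin{Assumption}\label{a.main}
There are a constant $\ell\ge0$ and a non-decreasing function $\psi$ such that the following hold.
\begin{itemize}
\item[\rm(i)] $\xi$ is bounded by $L$ and is $L$-Lipschitz on $\Omega$.
\item[\rm(ii)] For all values of the arguments,
$$|f_t(\omega,y,\sz,a)-f_{t'}(\omega',y,\sz',a)|\le L\big(|t-t'|^{1/2}+\|\omega_{t\wedge\cdot}-\omega'_{t'\wedge\cdot}\|\big)+\ell|\sz-\sz'|.$$
\item[\rm(iii)] $f$ is continuous in $(y,a)$, and $|f_t(\omega,y,0,a)|\le\psi(|y|)$.
\item[\rm(iv)] $(y-y')\big(f_t(\omega,y,\sz,a)-f_t(\omega,y',\sz,a)\big)\le L|y-y'|^2$.
\end{itemize}
\end{Assumption}

\begin{Remark}
Conditions {\rm(iii)} and {\rm(iv)} are those of Pardoux \cite{pard}. No modulus of continuity in $y$ enters our estimates, and the growth in $y$ is arbitrary. We assume no convexity in $(y,z)$.
\end{Remark}

\subsection{Formulation and main result}

By \cite{pard}, for each control $\alpha$ the BSDE
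\begin{equation}\label{bsde}
y^\alpha_t=\xi(X^\alpha)+\int_t^Tf_r(X^\alpha,y^\alpha_r,\sz^\alpha_r,\alpha_r)\,dr-\int_t^T\sz^\alpha_r\cdot dW_r
\end{equation}
has a unique square integrable solution, and the usual comparison theorem and $L^2$ stability estimate hold. The quantity to be computed is
\begin{equation}\label{value}
Y_0:=\sup_\alpha y_0^\alpha .
\end{equation}
In the well-posedness theories of \cite{stz,pos}, the representation formula identifies \eqref{value} with the initial value of the solution of the 2BSDE
$$Y_t=\xi+\int_t^TF_r(B,Y_r,Z_r,\widehat a_r)\,dr-\int_t^TZ_r\cdot dB_r+K_T-K_t,\quad\text{quasi-surely},$$
where $B$ is the canonical process and $\widehat a$ is the density of $\langle B\rangle$. We shall only use \eqref{value}.

Let $h:=T/n$ and $t_k:=kh$. The path $\omega\oplus_kx$ equals $\omega$ up to $t_{k-1}$, moves linearly to $\omega_{t_{k-1}}+\sqrt h\,x$ at time $t_k$, and is then constant. The scheme is defined by $U_n:=\xi$ and $U_{k-1}:=\sup_{\mu\in\Theta}u_k^\mu$, where
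\begin{equation}\label{scheme}
\begin{aligned}
z_k^\mu(\omega)&:=h^{-1/2}a_\mu^{-1}\int U_k(\omega\oplus_kx)\,x\,\mu(dx),\\
u_k^\mu(\omega)&=\int U_k(\omega\oplus_kx)\,\mu(dx)+hF_{t_{k-1}}\big(\omega,u^\mu_k(\omega),z^\mu_k(\omega),a_\mu\big).
\end{aligned}
\end{equation}
Its output is the number $Y_0^n:=U_0$. We impose the usual condition for the scheme to be monotone,
\begin{equation}\label{cfl}
Lh\le\tfrac12\qquad\text{and}\qquad \ell\sqrt h\,|a_\mu^{-1/2}x|\le1\quad\text{for $\mu$-a.e.\ $x$ and all }\mu\in\Theta.
\end{equation}
The first inequality ensures that \eqref{scheme} determines $u_k^\mu$. The second one is void if the generator does not depend on $z$.

\begin{Theorem}\label{t.main}
Let Assumption \ref{a.main} and condition \eqref{cfl} hold. For every $\eta>0$ there is a constant $C$, depending only on $(d,p,T,L,\ell,\psi,\eta)$, such that
$$|Y_0^n-Y_0|\le C\,n^{\frac1p-\frac12+\eta}.$$
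In particular, the error is $O(n^{-1/3+\eta})$ if the steps have bounded sixth moments.
\end{Theorem}

\begin{Remark}\label{r.sharp}
For each $p\in(2,6]$, the estimate is false for $\eta<0$. Take $d=T=1$, $f=0$ and $\Theta=\{\mu\}$. Here $\mu$ has mass $1/(2n)$ at each of $\pm n^{1/p}$, and its remaining mass lies on two opposite points of $[-1,1]$, chosen so that $a_\mu=1$. Let $\xi(\omega):=1\wedge\max_k|\omega_{t_k}-\omega_{t_{k-1}}|$. The assumptions hold with $L=2$, for all $n\ge4$. The walk makes a large step with probability at least $1-e^{-1}$, so that
$$Y_0^n\ge(1-e^{-1})\,n^{\frac1p-\frac12},\qquad\text{while}\qquad Y_0\le C\sqrt{(\log n)/n}.$$
\end{Remark}

Our first consequence concerns the central limit theorem under a sublinear expectation $\widehat\E$; see \cite{peng} for the definitions. Let $\mathcal N_G$ be the $G$-normal distribution associated with $G(\gamma):=\frac12\sup_{a\in\Ac}\Tr(a\gamma)$.

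\begin{Corollary}\label{c.clt}
Let $(\chi_k)$ be i.i.d.\ in Peng's sense, with $\widehat\E[\varphi(\chi_1)]=\sup_{\mu\in\Theta}\int\varphi\,d\mu$ for Lipschitz $\varphi$. Then, for every $\eta>0$ and every $1$-Lipschitz function $\varphi$ on $\R^d$,
$$\Big|\widehat\E\Big[\varphi\Big(\frac{\chi_1+\dots+\chi_n}{\sqrt n}\Big)\Big]-\mathcal N_G[\varphi]\Big|\le C(d,p,L,\eta)\,n^{\frac1p-\frac12+\eta}.$$
\end{Corollary}

The method also applies when the volatility depends on the state, a case that we treat for control problems. Let $\mathsf U$ be a Polish space. Let $b$ and $\sigma$ be bounded Borel maps on $[0,T]\times\Omega\times\mathsf U$, with values in $\R^d$ and $\R^{d\times d}$, which have the regularity in $(t,\omega)$ of Assumption \ref{a.main}(ii), uniformly on $\mathsf U$. For a Lipschitz function $\xi$, let
$$J:=\sup\E[\xi(X)],\qquad dX_t=b_t(X,\alpha_t)\,dt+\sigma_t(X,\alpha_t)\,dW_t,\quad X_0=0.$$
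The supremum runs over all filtered spaces carrying a Brownian motion $W$ and a progressively measurable $\mathsf U$-valued process $\alpha$. Let $J^n_{\rm pc}$ be the same supremum over the processes $\alpha$ which are constant on each $[t_{k-1},t_k)$. Finally, fix a centered law $\mu$ with identity covariance and a finite moment of order $p$, and let
$$J^n:=\sup\E[\xi(\widehat X)],\qquad \widehat X_{t_k}=\widehat X_{t_{k-1}}+h\,b_{t_{k-1}}(\widehat X,\alpha_k)+\sqrt h\,\sigma_{t_{k-1}}(\widehat X,\alpha_k)\,x_k .$$
Here $\widehat X$ is interpolated linearly, and the supremum runs over all sequences such that $x_k$ has law $\mu$ and is independent of $(\alpha_1,\dots,\alpha_k,x_1,\dots,x_{k-1})$.

\begin{Theorem}\label{t.sde}
For every $\eta>0$ there is a constant $C$ such that, for all $n$,
$$|J-J^n|\le Cn^{\frac1p-\frac12+\eta}\qquad\text{and}\qquad 0\le J-J^n_{\rm pc}\le Cn^{-\frac13+\eta}.$$
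\end{Theorem}

\subsection{Causal coupling of martingales}

Let $(X_k)_{0\le k\le n}$ be an $\R^D$-valued martingale on a probability space $(\Omega',\Fc_n,\P)$, with filtration $(\Fc_k)$ and $X_0=0$. We write $\Delta X_k:=X_k-X_{k-1}$. The second martingale will be built from random marks in a Polish space $E$. For each $k$, we are given an $\Fc_{k-1}$-measurable random probability measure $\Lambda_k$ on $E$, and an $\Fc_{k-1}\otimes\Bc(E)$-measurable map $g_k$ with values in $\R^D$. Let $\nu_k$ be the image of $\Lambda_k$ under $g_k$.

\begin{Theorem}\label{t.coup}
Let $p\in(2,6]$ and $\eta>0$. Assume that, for every $k$, the measure $\nu_k$ is centered and
$$\int xx^\top\nu_k(dx)=\E[\Delta X_k\Delta X_k^\top|\Fc_{k-1}],\qquad\int|x|^p\nu_k(dx)\le1,\qquad\E[|\Delta X_k|^p|\Fc_{k-1}]\le1.$$
Then there is a probability measure $\Q$ on $\Omega'\times E^n$, with first marginal $\P$, under which the coordinates $e_1,\dots,e_n$ satisfy the following.
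\begin{itemize}
\item[\rm(i)] The conditional law of $e_k$ given $\Gc_{k-1}:=\Fc_{k-1}\vee\sigma(e_1,\dots,e_{k-1})$ is $\Lambda_k$.
\item[\rm(ii)] The process $S_k:=\sum_{j\le k}g_j(e_j)$ satisfies
$$\Big\|\max_{k\le n}|S_k-X_k|\Big\|_p\le C(D,p,\eta)\,n^{\frac1p+\eta}.$$
\end{itemize}
\end{Theorem}

Property (i) is what we call causality. Note that $X$ need not be a martingale for $(\Gc_k)$. If the conditional covariances of $X$ are deterministic and the $\nu_k$ are Gaussian, then $S$ is a Gaussian random walk. In this case Theorem \ref{t.coup} is a strong invariance principle with error $n^{1/6+\eta}$ under sixth moments, in any dimension. Further moments do not help, as the next result shows.

\begin{Proposition}\label{p.lower}
Let $X$ be a real random walk with bounded i.i.d.\ steps of mean $0$, variance $1$ and non-zero third moment. There is a constant $c>0$ with the following property. If $X$ and $S$ are adapted to a filtration $(\Gc_k)$, if $S_0=0$, and if $\Delta S_k$ is standard normal given $\Gc_{k-1}$ for all $k$, then
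$$\max_{k\le n}\|S_k-X_k\|_4\ge c\,n^{1/6}.$$
\end{Proposition}

\begin{Remark}
Proposition \ref{p.lower} shows that $1/3$ is the limit of our method. We do not know whether the exponent in Theorem \ref{t.main} can be raised above $1/3$ when the steps are bounded, nor whether the factor $n^\eta$ can be removed.
\end{Remark}

\section{Proof of the rates of convergence}\label{s.rate}

In this section we take Theorem \ref{t.coup} for granted. We apply it after dividing both martingales by a constant, and we set $\eps_n:=n^{1/p-1/2+\eta}$. The constant $C$ may change from line to line, with the dependence stated in the theorem being proved. We shall repeatedly use the following bound:
\begin{equation}\label{max}
\text{if }\|V_k\|_p\le C\sqrt h\text{ for all }k\le n,\quad\text{then}\quad\big\|\max_{k\le n}|V_k|\big\|_2\le Cn^{1/p}\sqrt h\le C\eps_n .
\end{equation}

\subsection{Preliminary results}

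Let $t\le t'$ and $a\in\Ac$, and let $\varphi$ be a bounded Lipschitz function of the path up to time $t'$. Consider the BSDE \eqref{bsde} on $[t,t']$ with constant control $a$ and terminal condition $\varphi$, along the path which equals $\omega$ up to time $t$ and $\omega_t+a^{1/2}(W_\cdot-W_t)$ afterwards. We denote its value at time $t$ by $\Ec^a_{t,t'}[\varphi](\omega)$. By comparison, if $\varphi$ is bounded by $K$ and $K$-Lipschitz, then the same is true of $\Ec^a_{t,t'}[\varphi]$ with the constant
$$e^{L(t'-t)}\big(K+(L+\psi(0))(t'-t)\big).$$
For $m\ge1$ and $\Bc\subset\Ac$, we define
$$v^{m,\Bc}_m:=\xi,\qquad v^{m,\Bc}_{j-1}:=\sup_{a\in\Bc}\Ec^a_{(j-1)T/m,\,jT/m}\big[v_j^{m,\Bc}\big].$$
All these functions are bounded by $C$ and are $C$-Lipschitz.

\begin{Lemma}\label{l.cont}
{\rm(i)} We have $v_0^{m,\Ac}\le Y_0$ for every $m$.

{\rm(ii)} For every $\eps>0$, there is a control $\alpha$ with finitely many values such that $y_0^\alpha\ge Y_0-\eps$ and $\sz^\alpha=\alpha^{1/2}z$, where $z$ is progressively measurable and $|y^\alpha|+|z|\le C$.
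\end{Lemma}

\begin{proof}
A supremum of continuous functions on $\Omega$ is the supremum of a countable subfamily. On each interval of the grid, we may thus select an $\eps/m$-optimal matrix as a measurable function of the past of the path. By backward induction, the resulting control satisfies $y_0^\alpha\ge v_0^{m,\Ac}-C\eps$. This proves (i).

Every control is a limit in measure of controls which are constant on the intervals of a uniform grid and take finitely many values. By the stability estimate and the continuity of $f$, these suffice in \eqref{value}. By comparison, such a control, with $m$ intervals and values in $\Bc$, satisfies $y_0^\alpha\le v_0^{m,\Bc}$. Hence $v_0^{m,\Bc}\ge Y_0-\eps$ for some $m$ and some finite $\Bc$. Let $\alpha$ be the control which selects a maximizer on each interval, so that $y_0^\alpha=v_0^{m,\Bc}$.

Let $[t,t+\delta]$ be contained in the $j$-th interval, let $a$ be the value of $\alpha$ there, and let $\E_t$ be the conditional expectation at time $t$. Then $y^\alpha_{t+\delta}=\Ec^a_{t+\delta,jT/m}[v^{m,\Bc}_j](X^\alpha)$ is a bounded $C$-Lipschitz function of $X^\alpha$. For $e\in\R^d$, Gaussian integration by parts in the direction $r\mapsto(r-t)e$ gives
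$$\big|\E_t\big[y^\alpha_{t+\delta}\,e\cdot(W_{t+\delta}-W_t)\big]\big|\le C\delta\,|a^{1/2}e|.$$
By \eqref{bsde}, the expectation on the left differs from $\E_t\int_t^{t+\delta}e\cdot\sz^\alpha_r\,dr$ by at most $|e|\,\delta\,(\E_t\int_t^{t+\delta}f_r^2\,dr)^{1/2}$, where $f_r$ is the generator along the solution. Divide by $\delta$ and let $\delta\to0$ along dyadic partitions. The conditional averages of $\sz^\alpha$ converge to $\sz^\alpha$ in $L^2$, so that $|e\cdot\sz^\alpha|\le C|\alpha^{1/2}e|$ almost everywhere, for all $e$. This means that $\sz^\alpha=\alpha^{1/2}z$ with $z:=\alpha^{-1/2}\sz^\alpha$ bounded by $C$.
\end{proof}

\begin{Lemma}\label{l.disc}
The functions $U_k$ and $u_k^\mu$ are bounded by $C$ and are $C$-Lipschitz. Moreover, $|a_\mu^{1/2}z_k^\mu|\le C$.
\end{Lemma}

\begin{proof}
By \eqref{cfl}, for $|\lambda|\le\ell$ the function $x\mapsto1+\sqrt h\,\lambda\cdot a_\mu^{-1/2}x$ is a probability density with respect to $\mu$. Suppose that $u:=u_k^\mu(\omega)$ exceeds $u':=u_k^\mu(\omega')$. By Assumption \ref{a.main}(ii) and (iv), there is such a $\lambda$ for which
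$$(1-Lh)(u-u')\le\int\big(U_k(\omega\oplus_kx)-U_k(\omega'\oplus_kx)\big)\big(1+\sqrt h\,\lambda\cdot a_\mu^{-1/2}x\big)\mu(dx)+Lh\|\omega-\omega'\|.$$
Since $\|\omega\oplus_kx-\omega'\oplus_kx\|\le\|\omega-\omega'\|$, the Lipschitz bound follows by backward induction. In the same way, $(1-Lh)|u|\le\sup|U_k|+h\psi(0)$. Finally, $\sqrt h\,|a_\mu^{1/2}z_k^\mu|$ is at most the standard deviation of $U_k(\omega\oplus_k\cdot)$ under $\mu$, which is at most $C\sqrt h$.
\end{proof}

\subsection{Proof of the main result}

We prove the two inequalities separately.

\begin{Lemma}
We have $Y_0^n\le Y_0+C\eps_n$.
\end{Lemma}

\begin{proof}
We first run the scheme forward. Let $\widehat X$ be the interpolated walk with steps $\sqrt h\,x_k$, and let $(\Fc_k)$ be its filtration. The step $x_k$ has conditional law $\mu_k$, where $\mu_k\in\Theta$ is $\Fc_{k-1}$-measurable, takes countably many values, and is chosen so that
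$$u_k:=u_k^{\mu_k}(\widehat X)\ge U_{k-1}(\widehat X)-h^2.$$
Write $a_k:=a_{\mu_k}$, $z_k:=z_k^{\mu_k}(\widehat X)$ and
$$\phi_k:=F_{t_{k-1}}(\widehat X,u_k,z_k,a_k),\qquad m_k:=h^{-1/2}\big(U_k(\widehat X)-\E[U_k(\widehat X)|\Fc_{k-1}]\big).$$
Then $U_k(\widehat X)=u_k-h\phi_k+\sqrt h\,m_k$. By Lemma \ref{l.disc}, $\phi_k$ and $\E[|m_k|^p|\Fc_{k-1}]$ are bounded by $C$. By the definition of $z_k$, the variable $m_k-z_k\cdot x_k$ is conditionally uncorrelated with $x_k$. We denote its conditional variance by $\varsigma_k^2$.

Apply Theorem \ref{t.coup} to the martingale with increments $(x_k,m_k)$. The marks are Brownian paths $(w,w')$ on $[0,h]$ with values in $\R^d\times\R$, and
$$g_k(w,w'):=h^{-1/2}\big(a_k^{1/2}w_h,\ a_k^{1/2}z_k\cdot w_h+\varsigma_kw'_h\big).$$
The covariances agree. Concatenate the marks into a process $(W,W')$. By causality, it is a Brownian motion for the filtration generated, on $[t_{k-1},t_k)$, by $\Gc_{k-1}$ and the part of the $k$-th mark seen so far. On this interval, set
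$$d\bar X_t=a_k^{1/2}dW_t,\qquad d\bar Y_t=-\phi_k\,dt+a_k^{1/2}z_k\cdot dW_t+\varsigma_k\,dW'_t,$$
starting from $\bar X_0=0$ and $\bar Y_0=Y_0^n$. By Theorem \ref{t.coup}(ii) and \eqref{max}, the random variable
$$\Rc:=\sqrt h+\|\bar X-\widehat X\|+|\bar Y_T-\xi(\widehat X)|+\max_k\sup_{t_{k-1}\le t\le t_k}\big(|\bar X_t-\bar X_{t_{k-1}}|+|\bar Y_t-u_k|\big)$$
satisfies $\|\Rc\|_2\le C\eps_n$.

Now let $\check y_t:=\Ec^{a_k}_{t,t_k}[v_k^{n,\Ac}](\bar X)$ on $[t_{k-1},t_k)$, and $\check y_T:=\xi(\bar X)$. On each interval, $\check y$ solves a BSDE driven by $W$, with some integrand $\check\sz$. Its jumps at the times $t_k$ are non-positive, and $\check y_0\le Y_0$ by Lemma \ref{l.cont}(i).

Put $\delta:=\bar Y-\check y$. Let $\tau$ be the first time $t$ at which $u_k\le\check y_t$, where $k$ is such that $t\in[t_{k-1},t_k)$, with $\tau:=T$ if there is no such time. In both cases $\delta_\tau\le C\Rc$. Before $\tau$, the monotonicity condition applies and gives
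$$\phi_k-f_t(\bar X,\check y_t,\check\sz_t,a_k)\le L\delta_t+\lambda_t\cdot(a_k^{1/2}z_k-\check\sz_t)+C\Rc,$$
for an adapted process $\lambda$ bounded by $\ell$. Let $\mathcal Z$ be the stochastic exponential of $\int\lambda\cdot dW$. Since the jumps of $\delta$ are non-negative, It\^o's formula for $e^{Lt}\delta_t$ on $[0,\tau]$ and Girsanov's theorem yield
$$Y_0^n-Y_0\le\delta_0\le C\,\E[\mathcal Z_T\Rc]\le C\|\Rc\|_2\le C\eps_n.\qedhere$$
\end{proof}

\begin{Lemma}
We have $Y_0\le Y_0^n+C\eps_n$.
\end{Lemma}

\begin{proof}
Take $\alpha$ and $z$ from Lemma \ref{l.cont}(ii) with $\eps=h$, and write $X:=X^\alpha$ and $y:=y^\alpha$. Let $\Fc_k$ be the Brownian $\sigma$-field at time $t_k$. For each value $a$ of $\alpha$, fix a law $\mu(a)\in\Theta$ with covariance $a$.

Apply Theorem \ref{t.coup} to the martingale $h^{-1/2}(X_{t_k},\int_0^{t_k}z\cdot dX)$, with marks $e_k=(\hat y_k,\hat z_k,a_k,x_k)$. Under $\Lambda_k$, the triple $(\hat y_k,\hat z_k,a_k)$ has the conditional law given $\Fc_{k-1}$ of $(y_t,z_t,\alpha_t)$, where $t$ is an independent uniform time in $[t_{k-1},t_k]$. Given this triple, $x_k$ has law $\mu(a_k)$. We set $g_k(e_k):=(x_k,\hat z_k\cdot x_k)$. The covariances agree by It\^o's isometry, and the moments of order $p$ are bounded because $z$ is bounded.

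Let $\widehat X$ be the interpolated walk with steps $\sqrt h\,x_k$, and define
$$\phi_k:=F_{t_{k-1}}(X,\hat y_k,\hat z_k,a_k),\qquad\widetilde Y_k:=y_0+\sum_{j\le k}\big(\sqrt h\,\hat z_j\cdot x_j-h\phi_j\big).$$
Let also $I_k:=\int_{t_{k-1}}^{t_k}F_t(X,y_t,z_t,\alpha_t)\,dt$. Both $h\phi_k$ and $I_k$ are bounded by $Ch$, and Assumption \ref{a.main}(ii) gives
$$\big|\E[h\phi_k|\Gc_{k-1}]-\E[I_k|\Fc_{k-1}]\big|\le Ch^{3/2}.$$
Doob's inequality, used once in each of the two filtrations, shows that $\|\max_k|\sum_{j\le k}(h\phi_j-I_j)|\|_2\le C\sqrt h$. Moreover, $\|\hat y_k-y_{t_{k-1}}\|_p\le C\sqrt h$. By Theorem \ref{t.coup}(ii) and \eqref{max}, the random variable
$$\Rc:=\|X-\widehat X\|+|\widetilde Y_n-\xi(X)|+\max_k|\hat y_k-\widetilde Y_{k-1}|$$
satisfies $\|\Rc\|_2\le C\eps_n$.

We now compare $\widetilde Y$ with the scheme. Let $\E'_k$ be the conditional expectation given $\Gc_{k-1}$ and $(\hat y_k,\hat z_k,a_k)$. By causality, $x_k$ has law $\mu(a_k)$ under $\E_k'$. Put
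$$u_k:=u_k^{\mu(a_k)}(\widehat X),\qquad z_k':=z_k^{\mu(a_k)}(\widehat X),\qquad\delta_k:=\widetilde Y_k-U_k(\widehat X),\qquad\delta_k':=\widetilde Y_{k-1}-u_k .$$
Then $\delta_{k-1}\le\delta'_k$, and \eqref{scheme} gives
$$\delta_k'=\E_k'[\delta_k]+h\big(\phi_k-F_{t_{k-1}}(\widehat X,u_k,z'_k,a_k)\big),\qquad a_k^{1/2}(\hat z_k-z_k')=h^{-1/2}a_k^{-1/2}\E'_k[\delta_kx_k].$$
Let $\Rc_k:=\sup_{t\le t_{k-1}}|X_t-\widehat X_t|+|\hat y_k-\widetilde Y_{k-1}|$, so that $\Rc_k\le\Rc$. If $\hat y_k\le u_k$, then $\delta_k'\le\Rc_k$. If $\hat y_k>u_k$, the monotonicity condition gives
$$(1-Lh)\,\delta_k'\le\E_k'[\delta_k\,l_k]+Ch\Rc_k,\qquad l_k:=1+\sqrt h\,\lambda_k\cdot a_k^{-1/2}x_k,$$
where $|\lambda_k|\le\ell$ and $\lambda_k$ is known under $\E'_k$. We take $\lambda_k:=0$ in the first case. Then $l_k\ge0$ by \eqref{cfl}, while $\E'_k[l_k]=1$ and $\E'_k[l_k^2]\le1+\ell^2h$.

Iterate the last inequality up to the first index with $\hat y_k\le u_k$, or up to $n$, where $\delta_n\le C\Rc$. We obtain
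$$Y_0-h-Y_0^n\le\delta_0\le C\,\E[l_1\cdots l_n\Rc]\le C\|\Rc\|_2\le C\eps_n.\qedhere$$
\end{proof}

The two lemmas together prove Theorem \ref{t.main}.

\begin{proof}[Proof of Corollary \ref{c.clt}]
Take $T=1$, $f=0$ and $\xi(\omega)=\varphi(\omega_1)$. By Peng's definition of independence, $Y_0^n$ is the sublinear expectation in the statement, and $Y_0=\mathcal N_G[\varphi]$ by \cite{dhp}. The bound on $\xi$ was only used to bound the generator, so here the constant does not depend on $\sup|\varphi|$. An unbounded $\varphi$ is handled by truncation.
\end{proof}

\subsection{Controlled diffusions}

\begin{proof}[Proof of Theorem \ref{t.sde}]
Let $\alpha$ be a control with state process $X$. On each interval $[t_{k-1},t_k]$, replace $b_t(X,\alpha_t)$ and $\sigma_t(X,\alpha_t)$ by $b_{t_{k-1}}(X,\alpha_t)$ and $\sigma_{t_{k-1}}(X,\alpha_t)$. This changes the two integrals by at most $C\sqrt h$ in $L^2$, uniformly in time. Apply Theorem \ref{t.coup} to the frozen stochastic integral divided by $\sqrt h$, with marks $(\alpha_k,x_k)$. Here $\alpha_k$ has the conditional law of $\alpha_t$ at a uniform time of $[t_{k-1},t_k]$, the variable $x_k$ is independent of it with law $\mu$, and $g_k:=\sigma_{t_{k-1}}(X,\alpha_k)x_k$. Treating the drift as in the previous proof, we get
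$$X_{t_k}=\sum_{j\le k}\big(h\,b_{t_{j-1}}(X,\alpha_j)+\sqrt h\,\sigma_{t_{j-1}}(X,\alpha_j)x_j\big)+\Rc_k,\qquad\big\|\max_k|\Rc_k|\big\|_2\le C\eps_n.$$
By causality, $x_k$ is independent of $\Gc_{k-1}\vee\sigma(\alpha_k)$, so the sequence $(\alpha_k,x_k)$ is admissible. Let $\widehat X$ be its Euler scheme. The stochastic sums in $X$ and $\widehat X$ are martingales in the same filtration. Doob's inequality, \eqref{max} and Gronwall's lemma then give $\E\|X-\widehat X\|^2\le C\eps_n^2$. Hence $J\le J^n+C\eps_n$.

Conversely, start from an admissible sequence, with $\Fc_k$ generated by $\alpha_1,\dots,\alpha_{k+1}$ and $x_1,\dots,x_k$. Apply Theorem \ref{t.coup} to the martingale $\sum_{j\le k}\sigma_{t_{j-1}}(\widehat X,\alpha_j)x_j$, with Brownian paths $w$ on $[0,h]$ as marks and $g_k:=h^{-1/2}\sigma_{t_{k-1}}(\widehat X,\alpha_k)w_h$. The marks form a Brownian motion, for which the control equal to $\alpha_k$ on $[t_{k-1},t_k)$ is admissible. By the same estimates, its state process $X$ satisfies $\E\|X-\widehat X\|^2\le C\eps_n^2$. Hence $J^n\le J^n_{\rm pc}+C\eps_n$. Since $J^n_{\rm pc}\le J$, the first claim follows. The second one is obtained by choosing $\mu$ Gaussian and $p=6$.
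\end{proof}

\section{Proof of the coupling theorem}\label{s.coup}

We fix an integer $q\ge2$ with $q\eta\ge8$. In this section, $C$ depends only on $(D,p,\eta)$. We may assume that $n$ is large, since for bounded $n$ the marks can be drawn independently given $\Fc_n$.

\subsection{Preliminary results}

For functions of $\theta\in\R^D$, we write $\equiv$ when their Taylor expansions at $0$ agree up to degree $q$. The next lemma turns the Laplace transform of one law into that of another, by a polynomial change of the variable $\theta$. Its constants do not deteriorate when the covariance is ill-conditioned.

\begin{Lemma}\label{l.morse}
Let $0<s\le1$. Let $\zeta$ and $\chi$ be centered random vectors, with covariance matrices $\Gamma$ and $\Gamma'$, such that
$$|\zeta|,\,|\chi|\le2,\qquad\E|\zeta|^6,\ \E|\chi|^6\le12s^2,\qquad\Gamma\ge\tfrac14s^2I,\qquad\Gamma'\le4\Gamma.$$
Then there is a polynomial $V(\theta)$ with terms of degrees $2,\dots,q$, whose coefficients are linear functions of $\zeta$ depending measurably on the two laws, such that
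\begin{equation}\label{morse}
\E\big[e^{\zeta\cdot\theta+V(\theta)}\big]\equiv e^{\frac12\theta\cdot(\Gamma-\Gamma')\theta}\,\E\big[e^{\chi\cdot\theta}\big].
\end{equation}
All the coefficients of $V$ are bounded by $C$, and those of degree at least $3$ have $L^2$ norm at most $Cs$. If $\frac12\theta\cdot N\theta$ is the quadratic part of $V$, with $N$ symmetric, then $\E[N^2]\le Cs\,\Gamma^{1/2}$.
\end{Lemma}

The proof is given in the Appendix. Next, we reduce the theorem to the case of bounded increments.

\begin{Lemma}\label{l.trunc}
It is enough to prove Theorem \ref{t.coup}, with the bound $Cn^\eta\log^2n$ in {\rm(ii)}, under the following additional conditions. For some $s\le1$ with $C^{-1}\le ns^2\le C$, and for all $k$:
\begin{itemize}
\item the conditional law of $\Delta X_k$ and the measure $\nu_k$ are carried by the unit ball, and have sixth moments at most $s^2$;
\item their common covariance matrix $\Sigma_k$ satisfies $\Sigma_k\ge s^2I$.
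\end{itemize}
\end{Lemma}

\begin{proof}
Put $\beta:=n^{1/p}$, so that $\beta^{-p}=1/n$. Let $x$ be centered, with covariance $\Sigma$ and $\E|x|^p\le1$. Let $x'$ be the centered version of $x1_{|x|\le\beta}$. Its covariance $\Sigma'$ satisfies $\Sigma'\le\Sigma$ and $\Tr(\Sigma-\Sigma')\le2\beta^2/n$. Define
$$x'':=x'+\big(\Sigma-\Sigma'+\tfrac{\beta^2}{n}I\big)^{1/2}\epsilon,$$
where $\epsilon$ is independent of $x$ and uniform on $\{-1,1\}^D$. Then $x''$ is centered with covariance $\Sigma+\frac{\beta^2}nI$, and
$$|x''|\le C\beta,\qquad\E|x''|^6\le C\beta^6/n,\qquad\E|x''-x|^2\le C\beta^2/n,\qquad\E|x''-x|^p\le C.$$
Apply this operation, conditionally on $\Fc_{k-1}$, to $\Delta X_k$ and to $g_k(e_k)$. The signs used for $\Delta X_k$ are added to $\Fc_k$, and those used for $g_k(e_k)$ are added to the mark. The covariances still agree. After division by $C_1\beta$, with $C_1$ a large constant, the additional conditions hold with $s^2:=1/(C_1^2n)$.

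Suppose that the modified martingales have been coupled. The modification of $X$ is a martingale for $(\Fc_k)$, and that of $S$ is a martingale for $(\Gc_k)$, by (i). By Rosenthal's inequality for martingales, the maximum of each is at most $C\beta$ in $L^p$. Property (i) persists when the signs are integrated out. We obtain (ii) with the bound $Cn^{1/p+\eta}\log^2n$, which suffices because $\eta$ is arbitrary.
\end{proof}

\subsection{Construction of the coupling}

We work under the conditions of Lemma \ref{l.trunc}. We write $\E_{k-1}$ for the conditional expectation given $\Fc_{k-1}$, computed with a regular conditional law of $\Delta X_k$.

\medskip\noindent{\bf Step 1: the martingale transform.}
Let $\lambda>0$ be a small constant, to be fixed below. We define symmetric matrices $c_k$ by induction, starting from $c_0:=0$. Given $c_{k-1}$, let
$$T_k:=\tanh(\lambda c_{k-1}),\qquad\zeta_k:=\big(I+\tfrac s2T_k\Sigma_k^{-1/2}\big)\Delta X_k .$$
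The conditional covariance of $\zeta_k$ is $\Gamma_k:=(\Sigma_k^{1/2}+\frac s2T_k)^2$. Since $|T_k|\le1$ and $\Sigma_k^{1/2}\ge sI$, we have
$$|\zeta_k|\le\tfrac32|\Delta X_k|,\qquad\Sigma_k\le4\Gamma_k,\qquad\Gamma_k^{1/2}\le\tfrac32\Sigma_k^{1/2}.$$
We may therefore apply Lemma \ref{l.morse}, conditionally on $\Fc_{k-1}$, to $\zeta_k$ and a vector with law $\nu_k$. It provides $V_k$ and $N_k$, and we set
$$c_k:=c_{k-1}+N_k-(\Gamma_k-\Sigma_k),\qquad H_k(\theta):=\sum_{j\le k}\Big(V_j(\theta)-\tfrac12\theta\cdot(\Gamma_j-\Sigma_j)\theta\Big),\qquad\widetilde X_k:=\sum_{j\le k}\zeta_j .$$
The quadratic part of $H_k$ is $\frac12\theta\cdot c_k\theta$, and \eqref{morse} gives
\begin{equation}\label{key}
\E_{k-1}\big[e^{H_k(\theta)+\zeta_k\cdot\theta}\big]\equiv e^{H_{k-1}(\theta)}\int e^{x\cdot\theta}\nu_k(dx).
\end{equation}
The martingale $\widetilde X-X$ has increments bounded by $1$, and $\E_{k-1}|\zeta_k-\Delta X_k|^2\le Ds^2/4$. Since $ns^2\le C$, Rosenthal's inequality gives
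\begin{equation}\label{transform}
\Big\|\max_k|\widetilde X_k-X_k|\Big\|_p\le C.
\end{equation}

\medskip\noindent{\bf Step 2: the coefficients of $H_k$ stay small.}
Let $B_k:=c_k-c_{k-1}$. We have
$$\E_{k-1}[B_k]=-\tfrac s2\big(T_k\Sigma_k^{1/2}+\Sigma_k^{1/2}T_k\big)-\tfrac{s^2}4T_k^2 .$$
By Lemma \ref{l.morse}, there is a constant $C_0$, independent of $\lambda$, which bounds $|B_k|$ and the coefficients of $V_k$, and which satisfies
$$\E_{k-1}[B_k^2]=\E_{k-1}[N_k^2]+(\E_{k-1}[B_k])^2\le C_0s\,\Sigma_k^{1/2}+C_0s^2I .$$
We fix $\lambda:=1/C_0$. Then $e^{\pm\lambda B_k}\le I\pm\lambda B_k+\lambda^2B_k^2$. Recall the Golden--Thompson inequality $\Tr\,e^{A+B}\le\Tr(e^Ae^B)$, valid for symmetric matrices. With $\Phi_k:=\Tr\cosh(\lambda c_k)$ and $A:=\lambda c_{k-1}$, it gives
\begin{align*}
\E_{k-1}[\Phi_k]&\le\Phi_{k-1}+\lambda\Tr\big(\sinh A\ \E_{k-1}[B_k]\big)+\lambda^2\Tr\big(\cosh A\ \E_{k-1}[B_k^2]\big)\\
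&\le(1+Cs^2)\Phi_{k-1}+\lambda s\,\Tr\big((\cosh A-\sinh A\tanh A)\,\Sigma_k^{1/2}\big)\\
&\le(1+Cs^2)\Phi_{k-1}+Cs,
\end{align*}
because $\cosh x-\sinh x\tanh x=1/\cosh x\le1$. Hence $\E[\Phi_k]\le Cn$ for all $k\le n$.

Each coefficient of $H_k$ of degree at least $3$ is a martingale $M$ with increments bounded by $C_0$, whose conditional variances add up to at most $Cns^2\le C$. Thus $\E[e^{\pm\lambda M_k}]\le C$. Let $\tau$ be the first index at which some coefficient of $H_k$ exceeds $\log^2n$ in absolute value, with $\tau:=\infty$ if there is none. By Markov's inequality,
\begin{equation}\label{tau}
\P(\tau\le n)\le Cn^2e^{-\lambda\log^2n}\le Cn^{-6}.
\end{equation}

\medskip\noindent{\bf Step 3: the conditional densities.}
Let $R:=n^\eta$, and let $\rho$ be the probability density on $\R^D$ proportional to $\exp(-\sqrt{1+|x/R|^2})$. For $|y|\le2$ and every multi-index $\gamma$ with $|\gamma|\le q+1$,
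\begin{equation}\label{rho}
|\partial^\gamma\rho(x-y)|\le CR^{-|\gamma|}\rho(x).
\end{equation}
Let $P_k$ be the Taylor polynomial of degree $q$ of $e^{H_k}$, and define
$$\pi_k(x):=\big(P_k(-\partial)\rho\big)(x-\widetilde X_k).$$
For $k\le\tau$, the coefficients of $H_k$ are at most $\log^2n+C$, so those of $P_k$ are at most $C\log^qn$. Since $P_k(0)=1$, the function $\pi_k$ has integral $1$, and for large $n$ it lies between $\frac12\rho(\cdot-\widetilde X_k)$ and $\frac32\rho(\cdot-\widetilde X_k)$.

Write $[\,\cdot\,]_q$ for the Taylor polynomial of degree $q$ in $\theta$. Let $P$ be a polynomial of degree at most $q$ with coefficients bounded by $K$, and let $|y|\le2$. By Taylor's formula and \eqref{rho},
$$\big|\big(P(-\partial)\rho\big)(x-y)-\big([P(\theta)e^{y\cdot\theta}]_q(-\partial)\rho\big)(x)\big|\le CKR^{-q-1}\rho(x).$$
On the event $\{k\le\tau\}$, which belongs to $\Fc_{k-1}$, apply this to $(P_k,\zeta_k)$ and take $\E_{k-1}$. Apply it also to $(P_{k-1},y)$ and integrate against $\nu_k(dy)$. By \eqref{key}, the two main terms coincide. Hence, for large $n$,
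$$\big|\E_{k-1}[\pi_k]-\pi_{k-1}*\nu_k\big|\le C(\log n)^qR^{-q-1}\rho(\cdot-\widetilde X_{k-1})\le n^{-8}\,\pi_{k-1}*\nu_k .$$
With $\vartheta:=1-n^{-8}$, it follows that $\vartheta\,\E_{k-1}[\pi_k]\le\pi_{k-1}*\nu_k$ on $\{k\le\tau\}$.

We now correct $\pi_k$ so as to obtain an exact identity. Let $\bar\pi_0:=\rho$ and
$$\bar\pi_k:=\bar\pi_{k-1}*\nu_k+1_{k\le\tau}\,\vartheta^k\big(\pi_k-\E_{k-1}[\pi_k]\big).$$
The last inequality shows by induction that $\bar\pi_k\ge\vartheta^k\pi_k$ for $k\le\tau$. Therefore each $\bar\pi_k$ is a positive $\Fc_k$-measurable probability density, and
\begin{equation}\label{filter}
\E_{k-1}[\bar\pi_k(x)]=(\bar\pi_{k-1}*\nu_k)(x)\qquad\text{for all }x\in\R^D.
\end{equation}

\medskip\noindent{\bf Step 4: the change of measure.}
Let $\Q_0$ be the following measure on $\Omega'\times\R^D\times E^n$. Its first marginal is $\P$ and, given $\Fc_n$, the other coordinates $x_0,e_1,\dots,e_n$ are independent with laws $\rho,\Lambda_1,\dots,\Lambda_n$. We include $x_0$ in $\Gc_0$, and set
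$$x_k:=x_0+S_k,\qquad L_k:=\frac{\bar\pi_k(x_k)}{(\bar\pi_{k-1}*\nu_k)(x_k)},\qquad\Q:=L_1\cdots L_n\,\Q_0 .$$
Under $\Q_0$, the $\sigma$-field $\Fc_k$ and the variables $(x_0,e_1,\dots,e_k)$ are conditionally independent given $\Fc_{k-1}$. By \eqref{filter},
$$\E^{\Q_0}\big[L_k\,\big|\,\Gc_{k-1}\vee\sigma(e_k)\big]=1.$$
Thus $\Q$ is a probability measure, and the conditional law of $e_k$ given $\Gc_{k-1}$ is the same under $\Q$ as under $\Q_0$. This is property (i).

By induction on $k$, we have $\E^{\Q_0}[L_1\cdots L_k\,\varphi(x_k)|\Fc_n]=\int\varphi\,\bar\pi_k$ for every bounded Borel function $\varphi$. Taking $k=n$ and $\varphi=1$ shows that the first marginal of $\Q$ is $\P$. It also follows that, under $\Q$, the conditional density of $x_k$ given $\Fc_k$ is $\bar\pi_k$. On $\{k\le\tau\}$, the difference $\bar\pi_k-\vartheta^k\pi_k$ is non-negative, with mass at most $n^{-7}$. Hence
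$$\Q\big(k\le\tau,\ |x_k-\widetilde X_k|>R\log^2n\big)\le n^{-7}+\tfrac32\int_{|x|>R\log^2n}\rho(x)\,dx\le Cn^{-7}.$$
Sum over $k$ and use \eqref{tau}. Outside an event of probability $Cn^{-6}$, we have
$$|S_k-\widetilde X_k|\le|x_k-\widetilde X_k|+|x_0|\le2R\log^2n\quad\text{for all }k\le n.$$
On this exceptional event, $|S_k-\widetilde X_k|\le3n$. Since $p\le6$, these two bounds and \eqref{transform} give
$$\Big\|\max_k|S_k-X_k|\Big\|_p\le Cn^\eta\log^2n .$$
After integrating out $x_0$, we conclude by Lemma \ref{l.trunc}. \qed

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l.morse}]
Choose, measurably, an orthonormal basis in which $\Gamma={\rm diag}(\sigma_1^2,\dots,\sigma_D^2)$ with $\sigma_1\ge\dots\ge\sigma_D\ge s/2$. The bounds to be proved do not depend on the basis, up to constants. For a multi-index $\gamma$, let $i(\gamma)$ be the first index in its support, and let $\sigma_\gamma:=\sigma_{i(\gamma)}$. Thus $\sigma_\gamma$ is the largest $\sigma_i$ with $\gamma_i\ne0$.

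Let each of $x$ and $x'$ be a copy of $\zeta$ or of $\chi$, with any joint law. Then $\|x_i\|_2\le2\sigma_i$, and
$$\E[x_i^2x_l'^2]\le\|x_i\|_2\,\|x_i\|_6\,\|x_l'\|_6^2\le Cs\sigma_i .$$
By symmetry,
\begin{equation}\label{pair}
\|x_ix'_l\|_2\le C\big(s\min(\sigma_i,\sigma_l)\big)^{1/2}.
\end{equation}

We take logarithms in \eqref{morse}, and look for $V=V^{(2)}+\dots+V^{(q-1)}$, with $V^{(j)}$ homogeneous of degree $j$ and linear in $\zeta$. Since $V$ is centered, the terms of degree at most $2$ agree. For $2\le j\le q-1$, the equation in degree $j+1$ reads
$$\E\big[(\zeta\cdot\theta)V^{(j)}(\theta)\big]=\sum_{|\gamma|=j+1}r_\gamma\theta^\gamma .$$
Here $r_\gamma$ is a universal linear combination of two kinds of terms. The first is the cumulant of $\chi$ of index $\gamma$. The others are joint cumulants of at least two coefficients of $\zeta\cdot\theta+V^{(2)}+\dots+V^{(j-1)}$, whose multi-indices add up to $\gamma$. We solve the equation by
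$$V^{(j)}(\theta):=\sum_{|\gamma|=j+1}\frac{r_\gamma}{\sigma_\gamma^2}\,\zeta_{i(\gamma)}\,\frac{\theta^\gamma}{\theta_{i(\gamma)}} .$$
The coefficient of the term of index $\gamma$ is bounded by $2|r_\gamma|/\sigma_\gamma^2$, and its $L^2$ norm is $|r_\gamma|/\sigma_\gamma$.

Let first $j=2$, and write $\theta^\gamma=\theta_i\theta_l\theta_m$ with $i=i(\gamma)$. Then $r_\gamma$ is a multiple of $\E[\chi_i\chi_l\chi_m]-\E[\zeta_i\zeta_l\zeta_m]$. By boundedness, $|r_\gamma|\le C\sigma_i\sigma_l\le C\sigma_\gamma^2$. By \eqref{pair}, $|r_\gamma|\le C\sigma_\gamma(s\min(\sigma_l,\sigma_m))^{1/2}$. Therefore
\begin{equation}\label{N}
|N_{lm}|\le C\qquad\text{and}\qquad\E[N_{lm}^2]\le Cs\min(\sigma_l,\sigma_m).
\end{equation}
For $v\in\R^D$, we deduce that $\E|Nv|^2\le D\sum_{l,m}\E[N_{lm}^2]v_m^2\le Cs\sum_m\sigma_mv_m^2$. This is the bound $\E[N^2]\le Cs\,\Gamma^{1/2}$.

For $j\ge3$, we prove by induction that
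\begin{equation}\label{rgamma}
|r_\gamma|\le Cs\sigma_\gamma .
\end{equation}
As $s\le2\sigma_\gamma$, this implies that the coefficients of $V^{(j)}$ are bounded by $C$ and have $L^2$ norm at most $Cs$, as required.

A joint cumulant is a linear combination of expectations of products, in which each factor is evaluated on one of several independent copies. Consider such a product. It has at least two factors, all bounded by $C$, and its total degree is at least $4$. Every index $i$ which occurs in it satisfies $\sigma_i\le\sigma_\gamma$. Call a \emph{block} either a factor of degree at least $2$, or a pair of factors of degree $1$. By \eqref{pair}, \eqref{N} and the induction hypothesis, each block has $L^2$ norm at most $C(s\sigma_\gamma)^{1/2}$.

If the product contains two disjoint blocks, its expectation is at most $Cs\sigma_\gamma$ in absolute value, by the Cauchy--Schwarz inequality. Otherwise, it consists of exactly one factor of degree $1$ and one factor of degree at least $3$. Their $L^2$ norms are at most $C\sigma_\gamma$ and $Cs$, and the same bound follows. This proves \eqref{rgamma}.
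\end{proof}

\begin{proof}[Proof of Proposition \ref{p.lower}]
Let $(\Fc_k)$ be the filtration of $X$, with conditional expectations $\E_k$, and let $\kappa\ne0$ be the third moment of the steps. Put $G_k:=S_k-X_k$ and $\delta:=\max_k\|G_k\|_4$. Let $m_k$, $v_k$ and $w_k$ be the conditional moments of $G_k$ of orders $1$, $2$ and $3$ given $\Fc_k$.

We have $G_{k-1}+\Delta S_k=G_k+\Delta X_k$, and $\Delta S_k$ is standard normal and independent of $\Gc_{k-1}$. Raise this identity to the powers $1$, $2$ and $3$, and apply $\E_{k-1}$. We find
$$\E_{k-1}[\Delta m_k]=0,\qquad\E_{k-1}[\Delta v_k]=-2\,\E_{k-1}[\Delta X_k\Delta m_k],$$
$$\kappa+\E_{k-1}\big[\Delta w_k+3\Delta X_k\Delta v_k+3(\Delta X_k)^2\Delta m_k\big]=0 .$$
The first identity gives $\sum_k\E[(\Delta m_k)^2]\le\delta^2$. The second one then gives
$$\sum_k\E[(\Delta v_k)^2]=\E[v_n^2]-2\sum_k\E[v_{k-1}\Delta v_k]\le\delta^4+4\delta^2\sum_k\|\Delta m_k\|_2\le\delta^4+4\delta^3\sqrt n .$$
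Summing the third identity over $k$ and taking expectations, we obtain
$$n|\kappa|\le\delta^3+3\sqrt n\,\big(\delta^4+4\delta^3\sqrt n\big)^{1/2}+C\sqrt n\,\delta,$$
where $C$ depends only on the law of the steps. If $\delta\le cn^{1/6}$ with $c\le1$, the right-hand side is at most $Ccn$. This is impossible for $c$ small enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aw} Ahlswede, R., Winter, A. (2002). Strong converse for identification via quantum channels, {\sl IEEE Trans. Inform. Theory}, 48.

\bibitem{bbpsz} Bartl, D., Beiglb\"ock, M., Pammer, G., Schrott, S., Zhang, X. (2025). The Wasserstein space of stochastic processes in continuous time, preprint.

\bibitem{bdm} Briand, Ph., Delyon, B., M\'emin, J. (2001). Donsker-type theorem for BSDEs, {\sl Electron. Commun. Probab.}, 6.

\bibitem{bggl} Briand, Ph., Geiss, C., Geiss, S., Labart, C. (2021). Donsker-type theorem for BSDEs: rate of convergence, {\sl Bernoulli}, 27.

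\bibitem{cmu} Cattaneo, M.D., Masini, R.P., Underwood, W.G. (2025). Yurinskii's coupling for martingales, {\sl Ann. Statist.}, 53.

\bibitem{cstv} Cheridito, P., Soner, H.M., Touzi, N., Victoir, N. (2007). Second-order backward stochastic differential equations and fully nonlinear parabolic PDEs, {\sl Comm. Pure Appl. Math.}, 60.

\bibitem{dhp} Denis, L., Hu, M., Peng, S. (2011). Function spaces and capacity related to a sublinear expectation: application to $G$-Brownian motion paths, {\sl Potential Anal.}, 34.

\bibitem{dol} Dolinsky, Y. (2012). Numerical schemes for $G$-expectations, {\sl Electron. J. Probab.}, 17.

\bibitem{dns} Dolinsky, Y., Nutz, M., Soner, H.M. (2012). Weak approximation of $G$-expectations, {\sl Stochastic Process. Appl.}, 122.

\bibitem{ftw} Fahim, A., Touzi, N., Warin, X. (2011). A probabilistic numerical method for fully nonlinear parabolic PDEs, {\sl Ann. Appl. Probab.}, 21.

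\bibitem{jpr} Jakobsen, E.R., Picarelli, A., Reisinger, C. (2019). Improved order $1/4$ convergence for piecewise constant policy approximation of stochastic control problems, {\sl Electron. Commun. Probab.}, 24.

\bibitem{kmt} Koml\'os, J., Major, P., Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I, {\sl Z. Wahrsch. Verw. Gebiete}, 32.

\bibitem{k99} Krylov, N.V. (1999). Approximating value functions for controlled degenerate diffusion processes by using piece-wise constant policies, {\sl Electron. J. Probab.}, 4.

\bibitem{k20} Krylov, N.V. (2020). On Shige Peng's central limit theorem, {\sl Stochastic Process. Appl.}, 130.

\bibitem{mp} Monrad, D., Philipp, W. (1991). Nearby variables with nearby conditional laws and a strong approximation theorem for Hilbert space valued martingales, {\sl Probab. Theory Related Fields}, 88.

\bibitem{pard} Pardoux, E. (1999). BSDEs, weak convergence and homogenization of semilinear PDEs, in {\sl Nonlinear Analysis, Differential Equations and Control}, Kluwer.

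\bibitem{pp} Pardoux, E., Peng, S. (1990). Adapted solution of a backward stochastic differential equation, {\sl Systems Control Lett.}, 14.

\bibitem{peng} Peng, S. (2019). {\sl Nonlinear Expectations and Stochastic Calculus under Uncertainty}, Springer.

\bibitem{pz} Popier, A., Zhou, C. (2019). Second-order BSDE under monotonicity condition and liquidation problem under uncertainty, {\sl Ann. Appl. Probab.}, 29.

\bibitem{pos} Possama\"i, D. (2013). Second order backward stochastic differential equations under a monotonicity condition, {\sl Stochastic Process. Appl.}, 123.

\bibitem{pt} Possama\"i, D., Tan, X. (2015). Weak approximation of second-order BSDEs, {\sl Ann. Appl. Probab.}, 25.

\bibitem{rp} Rogers, L.C.G., Pitman, J.W. (1981). Markov functions, {\sl Ann. Probab.}, 9.

\bibitem{stz} Soner, H.M., Touzi, N., Zhang, J. (2012). Wellposedness of second order backward SDEs, {\sl Probab. Theory Related Fields}, 153.

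\bibitem{song} Song, Y. (2020). Normal approximation by Stein's method under sublinear expectations, {\sl Stochastic Process. Appl.}, 130.

\bibitem{str} Strassen, V. (1967). Almost sure behavior of sums of independent random variables and martingales, {\sl Proc. Fifth Berkeley Symp. Math. Statist. Probab.}, vol.~II.

\bibitem{tan} Tan, X. (2014). Discrete-time probabilistic approximation of path-dependent stochastic control problems, {\sl Ann. Appl. Probab.}, 24.

\end{thebibliography}
\end{document}
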